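# Esseen's constant and the extremal laws in the Berry–Esseen inequality at small Lyapunov ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Berry–Esseen inequality with the conjectured optimal constant $(\sqrt{10}+3)/(6\sqrt{2\pi})$ for all sums of independent, not necessarily identically distributed, random variables with Lyapunov ratio at most $1/100$. For every sufficiently small Lyapunov ratio we also solve the underlying extremal problem: the largest distance from the normal law is attained by binomial laws, and only by them. We determine the second term in the asymptotics of this largest distance.

## 1. Introduction

A *system* is a finite family $X_1,\dots,X_n$ of independent, centred, nondegenerate random variables with $\sigma_i^2=EX_i^2$ and $\beta_i=E|X_i|^3<\infty$. Put
$$S=\sum X_i,\quad B^2=\sum\sigma_i^2,\quad L=B^{-3}\sum\beta_i,\quad \Delta=\sup_x|P(S\le xB)-\Phi(x)|.$$
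A system is *binomial* if its members are identically distributed and take two values.

Esseen [2] showed that the constant in the inequality $\Delta\le CL$ is at least
$$C_E=\frac{\sqrt{10}+3}{6\sqrt{2\pi}}=0.4097\ldots,$$
and Zolotarev [14] conjectured that $C_E$ is the true value. A finer problem, going back to Kolmogorov and Zolotarev, is to determine
$$\Delta^*(\ell)=\sup\{\Delta:\ L=\ell\}.$$

The best previous results are as follows; see also the survey in Mattner and Shevtsova [5].

* Always $\Delta\le0.5583L$, and $\Delta\le0.4690L$ for i.i.d. summands (Shevtsova [11]).
* Chistyakov [1] proved $\Delta^*(\ell)\sim C_E\ell$ as $\ell\to0$. Shevtsova [10, Corollary 4.18] proved $\Delta\le C_EL+4L^{4/3}$.
* Schulz [8] proved $\Delta\le C_EL$ for binomial systems. Hipp and Mattner [4] had obtained the constant $1/\sqrt{2\pi}$ for symmetric binomial systems.
* He and Cheng [3] recently proved $\Delta\le C_EL$ for i.i.d. summands when $n\ge2\lceil\exp(10^{17})\rceil$.

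Our results require no assumption of identical distribution.

**Theorem 1.** Every system with $L\le1/100$ satisfies $\Delta<C_EL$. If, in addition, all $X_i$ are symmetric, then $\Delta<L/\sqrt{2\pi}$.

Binomial systems show that both constants are optimal. In particular, **the i.i.d. conjecture holds for all $n\ge35000$**. Indeed, Theorem 1 applies if $\beta_1/\sigma_1^3\le1.86$. Otherwise the bound $\Delta\le0.3328(\beta_1/\sigma_1^3+0.429)/\sqrt n$ of [9] suffices.

For $0<z<1$ let $\rho(z)=(z^2+(1-z)^2)/\sqrt{z(1-z)}$. For an integer $m\ge\ell^{-2}$, let $p_m\in(0,\frac12]$ be the unique solution of $\rho(p_m)=\ell\sqrt m$.

**Theorem 2.** There is $\ell_0>0$ such that, for $0<\ell\le\ell_0$, the supremum $\Delta^*(\ell)$ is attained and every system attaining it is binomial. Thus
$$\Delta^*(\ell)=\max_{m\ge\ell^{-2}}\Delta\big(\mathrm{Bin}(m,p_m)\big).$$
Moreover, as $\ell\to0$,
$$\Delta^*(\ell)=C_E\ell-c_*\ell^3+o(\ell^3),\qquad c_*=\frac{5471+1728\sqrt{10}}{172800\sqrt{2\pi}}=0.02524\ldots$$

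We do not settle the conjecture for $L>1/100$, and we do not compute $\ell_0$.

Following an idea of [5], we compare the summands with two-point laws. Here the comparison uses a fractional convolution power of an asymmetric two-point law. Its error is absorbed by the deficit in Esseen's moment inequality, which permits a calculation to order $L^3$ with only three moments. For Theorem 2 we prove stability and then make a local comparison with binomial laws. This two-stage plan appears for i.i.d. summands in [3], with different arguments. The proofs of the two theorems use neither [3] nor [8].

Throughout, $\phi=\Phi'$ and
$$c_0=\phi(0),\quad \gamma=\sqrt{10}+3,\quad\delta=1/\gamma=\sqrt{10}-3,\quad p=\tfrac{1-\delta}2,\quad q=1-p.$$
Then $C_E=c_0\gamma/6$, $\delta^2=1-6\delta$, and
$$\tfrac\gamma2(1+D^2)-3-D=\tfrac\gamma2(D-\delta)^2.\tag{1}$$
By upper semicontinuity, after possibly replacing all $X_i$ by $-X_i$, we have $\Delta=P(S\le xB)-\Phi(x)$ for some $x$. It therefore suffices to bound this signed difference.

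## 2. Three known tools

**Smoothing** (Prawitz [6]; this is the integrated form of Beurling's majorant [13]). For $h>0$ put $T=2\pi/h$, $s=t/T$, $v=\pi s=ht/2$, and
$$K(t)=(1-s)\frac{v}{\sin v}e^{iv}+s\quad(0<t<T),\qquad K(t)=0\quad(t\ge T).$$
A distribution function $F$ with finite mean and characteristic function $f$ satisfies
$$F(x)-\Phi(x)\le\frac1\pi\int_0^\infty\operatorname{Im}\Big[e^{itx}\big(K(t)\overline{f(t)}-e^{-t^2/2}\big)\Big]\frac{dt}t.\tag{2}$$
Since $\sin\pi s\ge\pi s(1-s)$, we have $|K|\le2$.

**The modulus of a characteristic function** (Prawitz [7]). Let $G$ be the greatest convex minorant of $(1-\cos y)/y^2$ on $[0,\infty)$. It is nonincreasing and at least $\frac12-\frac y{10}$. It equals $(1-\cos y)/y^2$ on $[4,2\pi]$ and vanishes beyond $2\pi$. The sine inequality above also gives $G(y)\ge\frac12(1-y/2\pi)_+^2$.

If $X$ is centred, with variance $\sigma^2$ and third absolute moment $\beta$, then for $t\ge0$,
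$$|Ee^{itX}|\le\exp\big(-\sigma^2t^2G(\eta t)\big),\qquad \eta=\beta/\sigma^2+E|X|\le2\beta/\sigma^2.\tag{3}$$
This follows from Jensen's inequality, because an independent copy $X'$ satisfies $E|X-X'|^3\le E(X-X')^2(|X|+|X'|)=2\sigma^2\eta$.

**Comparison with a normal law.** Tyurin's bound $\beta/6$ for the Zolotarev distance of order three ([12]; see also [5]) gives
$$|Ee^{itX}-e^{-\sigma^2t^2/2}|\le\beta|t|^3/6.\tag{4}$$

## 3. A two-point model for one summand

For $X$ as above, with characteristic function $f$, define
$$r=EX_+=EX_-,\quad a=\frac{EX_+^2}r,\quad b=\frac{EX_-^2}r,\quad H=a+b,\quad D=\frac{a-b}H,\quad w=\frac ra+\frac rb.$$
Cauchy–Schwarz gives $r/a\le P(X>0)$ and $r/b\le P(X<0)$, so $0<w\le1$. Put
$$\varepsilon=E\big[X_+(X-a)^2+X_-(X+b)^2\big],\qquad\zeta=\tfrac12\sigma^2H(1-D^2)(1-w).$$
Direct calculation gives
$$\sigma^2=wab,\qquad\beta=\tfrac12\sigma^2H(1+D^2)+\varepsilon,\qquad\sigma^2\eta=\sigma^2H+\varepsilon-\zeta.\tag{5}$$
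Let $g$ be the characteristic function of the centred law on $\{-b,a\}$.

**Lemma 3.** For all $t\ge0$,
$$|f(t)-1-w(g(t)-1)|\le\varepsilon t^3/6.\tag{6}$$
For $0\le Ht\le0.201$, put $\lambda=w\log g$. Then
$$|f-e^\lambda|\le(\varepsilon+\zeta)t^3/6,\qquad \max(|f|,|e^\lambda|)\le e^{-\sigma^2t^2/2+\beta t^3/5},$$
and
$$-\frac{\lambda(t)}{\sigma^2}=\frac{t^2}2+(1-3D^2+\vartheta)\frac{H^2t^4}{48}+iD\Big(\frac{Ht^3}6+\vartheta'\frac{H^3t^5}{40}\Big).$$
Here $\vartheta,\vartheta'$ are real, $|\vartheta|\le0.005+0.031D^2$, and $|\vartheta'|\le0.68$. As $Ht\to0$, uniformly in $D$, we have $\vartheta=o(1)$ and $\vartheta'=\frac23-D^2+o(1)$.

*Proof.* The function $j(x)=(e^{itx}-1)/x$ satisfies $|j''|\le t^3/3$, and $f-1=E[X_+j(X)]-E[X_-j(X)]$. Expand $j$ at $a$ and at $-b$, respectively. The linear terms vanish, which gives (6).

Since $|g-1|\le abt^2/2\le1/8$,
$$|g^w-1-w(g-1)|\le w(1-w)|g-1|^2\le\zeta Ht^4/8\le\zeta t^3/6.$$
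The modulus bounds follow from (3) and from $|g|^2=1-2ab(1-\cos Ht)/H^2$, using $\sigma^2H\le2\beta$.

Put $u=Ht/2$ and $\tau=\tan u$. Then $g=e^{iDu}(\cos u-iD\sin u)$, so
$$\lambda'(t)=-\frac{2\sigma^2}H\,\frac{\tau+iD\tau^2}{1+D^2\tau^2}.$$
Integrate this formula, using the following bounds for $u\le0.101$:
$$|\tau-u-\tfrac13u^3|\le0.14u^5,\quad\Big|\frac{\tau^3}{1+D^2\tau^2}-u^3\Big|\le1.01u^5,\quad\Big|\frac{\tau^2}{1+D^2\tau^2}-u^2\Big|\le0.68u^4.$$
Taylor expansion of the same formula gives the last assertion. ∎

## 4. The main inequality

Assume $B=1$ and $L\le1/100$. Let $F$ and $f$ now belong to $S$. Call an index $i$ *short* if $H_i\le3L$, and *long* otherwise. We write $\sum'$ for a sum over short indices.

Put $\eta_i'=\eta_i$ for short $i$ and $\eta_i'=9L/4$ for long $i$. For long $i$, (5) gives $\sigma_i^2\eta_i'\le\frac32\beta_i$. Define
$$h_0=\sum\sigma_i^2\eta_i',\qquad h=\max(h_0,\tfrac32L)\le2L,$$
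$$R={\sum}'(\varepsilon_i+\zeta_i)+\sum_{\rm long}\beta_i,\qquad A={\sum}'\sigma_i^2H_i(|D_i|-\delta)^2,\qquad \bar H={\sum}'\sigma_i^2H_i,$$
$$m_3={\sum}'\sigma_i^2H_i|D_i|,\quad m_4(t)=\tfrac12{\sum}'\sigma_i^2H_i^2(1-3D_i^2+\vartheta_i),\quad m_5={\sum}'\sigma_i^2H_i^3|D_i|.$$
By (5), we have $\bar H\le2L$, $m_3\le L$, $|m_4|\le3.06L^2$ and $m_5\le9L^3$. The *deficit* is
$$\mathcal D=\gamma L-3h-m_3-1.14R.$$

**Lemma 4.** If $h\ne h_0$, then $\mathcal D\ge0.04L$. If $h=h_0$, then $\mathcal D\ge3A+R/2$ and $|\bar H-h|\le1.5R$.

*Proof.* The inequality $2|D|+1-D^2\le\sqrt2(1+D^2)$ gives $m_3+R\le\sqrt2L$. This proves the first claim. For short $i$, (1) and (5) give
$$\gamma\beta_i-3\sigma_i^2\eta_i-\sigma_i^2H_i|D_i|=\tfrac\gamma2\sigma_i^2H_i(|D_i|-\delta)^2+(\gamma-3)\varepsilon_i+3\zeta_i.$$
For long $i$, we have $\gamma\beta_i-3\sigma_i^2\eta_i'\ge(\gamma-4.5)\beta_i$. Summation gives the second claim. The last follows from (5). ∎

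Apply (2) with this $h$, and split the integral at $t_0=(3/L)^{1/3}$ and $t_1=8\pi/(9L)$. Note that $t_0>6.69$, $Lt_0\le0.067$ and $t_1<T$.

**High frequencies.** For $t_1\le t\le T$, we have $ht>4$, and $G(t\eta_i')=0$ for long $i$. Hence (3) and Jensen's inequality give
$$|f(t)|\le\exp\Big(-t^2\sum\sigma_i^2G(t\eta_i')\Big)\le e^{-\omega^2/2},\qquad\omega=\frac2h\sin y,\quad y=\pi-v\in[0,\tfrac\pi3].\tag{7}$$
Also $|K|=s|1-y\cot y+iy|\le s\tan y$, because $0\le1-y\cot y\le y^2/2$. In the variable $\omega$, the measure $|K|\,dt/(\pi t)$ is therefore at most
$$T^{-2}\frac{\omega\,d\omega}{1-h^2\omega^2/4}\le T^{-2}\Big(1+\frac{h^2\omega^2}4+\frac{h^4\omega^4}4\Big)\omega\,d\omega.$$
Thus the contribution of $K\bar f$ on this range is at most
$$T^{-2}\big(1+\tfrac12h^2+2h^4-\Gamma\big),\qquad \Gamma=\int_0^1\omega\big(e^{-\omega^2/2}-|f(t(\omega))|\big)\,d\omega\ge0.$$

**Intermediate frequencies.** Here we use $|f(t)|\le\exp(-t^2G(2Lt))$. On $[t_0,1/(2L)]$ this is at most $\exp(-t^2/2+Lt^3/5)$, and this exponent has derivative at most $-0.7t$. On $[1/(2L),t_1]$ it is at most $e^{-0.057/L^2}$. Including the whole Gaussian tail beyond $t_0$, the contribution is at most
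$$e_L=2t_0^{-2}e^{-t_0^2/2}+2e^{-0.057/L^2}\le10^{-5}L^3.$$
Clearly $e_L=o(L^3)$ as $L\to0$.

**Low frequencies.** For $t\le t_0$ put
$$f^*={\prod}'e^{\lambda_i}\prod_{\rm long}e^{-\sigma_i^2t^2/2}.$$
Telescoping, Lemma 3, (4) and $\sigma_i^2\le L^{2/3}$ give $|f-f^*|\le Rt^3e^{-0.46t^2}/6$. Since $|K|\le v/\sin v\le1.001$, replacing $f$ by $f^*$ costs at most $0.19c_0R$.

Write $K\overline{f^*}=e^{-t^2/2+\alpha+i\psi}$, where
$$\alpha=\log|K|-m_4t^4/24,\qquad\psi=\arg K-{\sum}'\operatorname{Im}\lambda_i.$$
Put $\langle u\rangle=\sqrt{2/\pi}\int_0^{t_0}u(t)e^{-t^2/2}dt$. We have proved
$$F(x)-\Phi(x)\le c_0\big(\mathcal I(x)+0.19R+0.032h^4\big)+T^{-2}(1-\Gamma)+e_L,\tag{8}$$
where
$$\mathcal I(x)=\big\langle t^{-1}\operatorname{Im}[e^{itx}(e^{\alpha+i\psi}-1)]\big\rangle.$$
The moments $\langle1\rangle,\langle t^2\rangle,\langle t^4\rangle,\langle t^6\rangle$ fall short of $1,1,3,15$ by less than $10^{-5}$.

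The real and imaginary parts of $Ke^{-iv}$ give
$$|K|\ge1+(1-4s)v^2/6,\qquad\sin(v-\arg K)=s\sin v/|K|.$$
Together with $|K|\le v/\sin v$ and $v\le0.067$, these imply
$$(0.999-4s)\frac{h^2t^2}{24}\le\log|K|\le1.001\frac{h^2t^2}{24},\qquad0\le\arg K\le v-sv+\frac{sv^3}3.\tag{9}$$
They also give $\log|K|=v^2/6+O(v^3)$ and $\arg K=v-sv+O(v^4)$. Consequently
$$|\psi|\le\bar\psi:=\frac{ht}2-\frac{h^2t^2}{4\pi}+\frac{h^4t^4}{48\pi}+\frac{m_3t^3}6+0.017m_5t^5,$$
and
$$0.733Lt\le\bar\psi\le Lt(1+0.168t^2)\le0.6,\qquad|\alpha|\le L^2(0.168t^2+0.128t^4)\le0.027.\tag{10}$$

We have $|e^{\alpha+i\psi}-1|=e^{\alpha/2}\sqrt Y$, where
$$Y=4\sin^2(\psi/2)+4\sinh^2(\alpha/2)\le\bar\psi^2-0.082\bar\psi^4+1.001\alpha^2.$$
Use $\sqrt Y\le(\bar\psi+Y/\bar\psi)/2$ and $0.986\le e^{\alpha/2}\le1+\alpha/2+0.13\alpha^2$. This gives
$$|e^{\alpha+i\psi}-1|\le\bar\psi+\tfrac12\alpha\bar\psi-\tfrac1{25}\bar\psi^3+0.56\alpha^2/\bar\psi.$$
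The polynomial $\bar\psi$ is positive on $(0,\infty)$, so extending the integral gives
$$\langle\bar\psi/t\rangle\le h/2+m_3/6-T^{-2}/c_0+0.011h^4+0.051m_5.$$
The term $T^{-2}$ cancels in (8), and we obtain the main inequality
$$F(x)-\Phi(x)\le C_EL-\frac{c_0}6\mathcal D-T^{-2}\Gamma+c_0M,\tag{11}$$
where
$$M=0.051m_5+\Big\langle\frac{\alpha\bar\psi}{2t}\Big\rangle-\Big\langle\frac{\bar\psi^3}{25t}\Big\rangle+\Big\langle\frac{0.56\alpha^2}{t\bar\psi}\Big\rangle+0.043h^4+3\cdot10^{-5}L^3.$$
Dropping the negative term and using (10),
$$M\le(0.459+0.480+0.308+0.007)L^3\le1.26L^3.\tag{12}$$

## 5. Proof of Theorem 1

Suppose that $F(x)-\Phi(x)\ge C_EL$. We show that $M<0$, contradicting (11).

By (11), (12) and Lemma 4,
$$h=h_0,\quad\mathcal D\le7.56L^3,\quad A\le2.52L^3,\quad R\le15.2L^3,\quad T^{-2}\Gamma\le0.503L^3.$$
Since $|m_3-\delta\bar H|\le\sqrt{A\bar H}$, we have $m_3\le0.3471L$. The definition of $\mathcal D$ then gives $h\ge1.937L$. Therefore
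$$A\le(0.0115)^2h,\quad R\le0.0008h,\quad|\bar H-h|\le0.0012h,\quad\Gamma\le0.053,$$
and $H_i\le1.55h$ for short $i$.

**The spans are concentrated.** Put $W=T^2\sum\sigma_i^2G(T\eta_i')$. If $W\ge0.51$, then for $\omega\le1$ the first bound in (7) gives $|f(t)|\le e^{-(t/T)^2W}\le e^{-1/2}$. This would imply $\Gamma\ge1-\frac32e^{-1/2}>0.09$.

Thus $W<0.51$, and so $\sum\sigma_i^2(1-\eta_i'/h)_+^2\le1.02/T^2$. The $\eta_i'$ have weighted mean $h$. Hence, by (5) and $T\ge100\pi$,
$${\sum}'\sigma_i^2(H_i-h)_+\le\sum\sigma_i^2(h-\eta_i')_++R\le1.01h/T+R\le0.0041h.\tag{13}$$

**The moments.** First, $\theta:=m_3/h\in[0.15,0.175]$. Cauchy–Schwarz and (13) give
$$0.9976\le h^{-2}{\sum}'\sigma_i^2H_i^2\le1.0012+1.55\cdot0.0041\le1.0076.$$
Since $\sum'\sigma_i^2H_i^2(|D_i|-\delta)^2\le1.55hA$, Minkowski's inequality gives
$$0.0218\le h^{-2}{\sum}'\sigma_i^2H_i^2D_i^2\le0.0315.$$
It follows that $0.448\le m_4/h^2\le0.474$. Finally, $|D|\le\frac14+3(|D|-\delta)^2$ and (13) give
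$$m_5\le h^2m_3+{\sum}'\sigma_i^2H_i(H_i^2-h^2)_+|D_i|\le(\theta+0.005)h^3,$$
because $\frac14\cdot1.55\cdot2.55\cdot0.0041+3\cdot1.41\cdot(0.0115)^2<0.005$.

**The sign of $M$.** We have $s\le0.0032t\le0.0032+0.0008t^2$. By (9) and the moment bounds, on $(0,t_0]$,
$$0.986-0.478t^2\le\frac{24\alpha}{h^2t^2}\le1.001-0.448t^2,$$
$$0.498+(\theta-0.003)\frac{t^2}6\le\frac{\bar\psi}{ht}\le0.5+(\theta+0.001)\frac{t^2}6.$$
Consider the three averaged terms of $M/h^3$. Up to a total truncation error below $10^{-5}$, they are at most, respectively,
$$\tfrac1{48}\big[1.001(0.5+0.5(\theta+0.001))-0.448(1.494+2.5(\theta-0.003))\big]\le-0.00343-0.0129\theta,$$
$$-\tfrac1{25}\big[0.498^3+1.5\cdot0.498^2(\theta-0.003)+1.25\cdot0.498\cdot0.147^2\big]\le-0.00543-0.0148\theta,$$
$$\frac{0.56}{0.498\cdot576}(1.202+0.065)^2\le0.00315.$$
The last line uses Minkowski's inequality and
$$|24\alpha/(h^2t)|\le|0.9935t-0.463t^3|+(0.0075t+0.015t^3).$$
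The term $0.051m_5/h^3$ is at most $0.051\theta+0.00026$. All remaining terms, including the truncation error, total at most $0.00088$. Thus
$$M/h^3\le-0.00457+0.0233\theta<-0.0004,$$
as required.

**Symmetric summands.** Now $D_i=0$ and $m_3=m_5=0$. Replace $\gamma$ by $6$ in $\mathcal D$, and $C_E$ by $c_0$ in (11). Since $R\le L$, the proof of Lemma 4 gives $\mathcal D\ge0.36L$ if $h\ne h_0$, and $\mathcal D\ge0.36R$ otherwise.

If $F(x)-\Phi(x)\ge c_0L$, it follows that $h=h_0\ge1.998L$ and $R\le0.00106h$. The argument above gives (13) with $0.0043$ in place of $0.0041$, and then $0.495\le m_4/h^2\le0.507$. Hence
$$0.986-0.511t^2\le\frac{24\alpha}{h^2t^2}\le1.001-0.495t^2,\qquad0.498\le\frac{\bar\psi}{ht}\le0.5.$$
The same three estimates now give $M/h^3\le-0.0049-0.0049+0.0037+0.0009<0$. ∎

## 6. Nearly extremal systems

Define
$$Q(y)=\frac{59\delta-93}{2160}-\frac{4+3\delta}{24}\,y-\frac{1+\delta}4\,y^2.$$
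Its maximum is at $y_*=-(4+3\delta)/(12+12\delta)$, and
$$Q(y_*)=\frac{747\delta-269}{17280},\qquad c_*=-c_0\big(\gamma/\sqrt{10}\big)^3Q(y_*).$$
From now on we consider sequences of systems and suppress the sequence index. The letters $c,C$ denote positive constants independent of that index.

**Proposition 5 (stability).** Suppose that $B=1$, $L\to0$ and
$$F(x)-\Phi(x)\ge C_EL-c_*L^3-o(L^3).\tag{14}$$
Then the left side equals $C_EL-c_*L^3+o(L^3)$, and $x/h\to y_*$. Moreover, there is a set of indices $I$ such that, with $\chi_i=\mathbf 1\{i\in I,\ X_i>0\}$,
$$X_i/h=\chi_i-p\mathbf 1_I(i)+Y_i,\qquad\sum E(Y_i^2+|Y_i|^3)\to0.\tag{15}$$

*Proof.* By (11), (12) and Lemma 4, eventually $h=h_0$, with $\mathcal D+A+R=O(h^3)$ and $\Gamma=O(h)$. Thus $m_3=\delta h+O(h^2)$ and $h/L\to\gamma/\sqrt{10}$. In particular, eventually $H_i\le1.55h$ for short $i$.

The function $f$ is $1$-Lipschitz and the integrand defining $\Gamma$ is nonnegative. So $\Gamma\to0$ implies $|f(T)|\to1$, and hence $\sum(1-|f_i(T)|)\to0$. For short $i$, (6) gives
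$$1-|f_i(T)|+\frac{\varepsilon_iT^3}6\ge w_i(1-|g_i(T)|)\ge\sigma_i^2\frac{1-\cos H_iT}{H_i^2}\ge ch^{-4}\sigma_i^2(H_i-h)^2.$$
Therefore
$${\sum}'\sigma_i^2(H_i-h)^2\le o(h^4)+ChR.\tag{16}$$
Under the probability weights $\sigma_i^2$, the long indices thus have vanishing mass, and $H_i/h\to1$ and $|D_i|\to\delta$ in probability.

Let $\kappa=\sum'\sigma_i^2H_iD_i$. Uniformly in $x$,
$$\mathcal I(x)=e^{-x^2/2}\big(h/2+\kappa(1-x^2)/6\big)+O(h^2).$$
Since $|\kappa|\le m_3$ and $|1-x^2|e^{-x^2/2}\le1$, (8) and (14) force $x\to0$ and $\kappa/h\to\delta$. Hence $D_i\to\delta$ in probability.

Put $\alpha_0=t^2/24-(1-3\delta^2)t^4/48$ and $\psi_0=t/2+\delta t^3/6$. Lemma 3 and the expansions of $K$ give
$$e^\alpha\sin\psi=\frac{ht}2+\frac{\kappa t^3}6-\frac{h^2t^2}{4\pi}+h^3\Big(\frac{\delta(2-3\delta^2)t^5}{120}+\alpha_0\psi_0-\frac{\psi_0^3}6\Big)+o(h^3),$$
$$e^\alpha\cos\psi-1=h^2(\alpha_0-\psi_0^2/2)+o(h^2).$$
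On $[0,t_0]$ the remainders are bounded by the indicated orders times a fixed polynomial vanishing at $0$. Multiply the first line by $t^{-1}\cos tx$ and the second by $t^{-1}\sin tx$, then add and integrate. Using the Gaussian moments $1,3,15,105$ and $\delta^2=1-6\delta$, we get
$$\mathcal I(x)=h/2+\kappa/6-T^{-2}/c_0+h^3Q(x/h)+o(h^3+hx^2).\tag{17}$$
Thus (8) becomes
$$F(x)-\Phi(x)\le C_EL-\tfrac{c_0}6(\mathcal D+m_3-\kappa)+c_0h^3Q(x/h)+o(h^3+hx^2).$$
Comparison with (14) proves the first two assertions. It also gives $\mathcal D+m_3-\kappa=o(h^3)$.

Now divide all $X_i$ by $h$. Lemma 4, (16) and the identity $(D-\delta)^2=(|D|-\delta)^2+2\delta(|D|-D)$ yield
$${\sum}'\big[\varepsilon_i+\zeta_i+\sigma_i^2(H_i-1)^2+\sigma_i^2H_i(D_i-\delta)^2\big]+\sum_{\rm long}\beta_i\to0.\tag{18}$$
Let $I$ consist of the short indices for which $|H_i-1|$, $|D_i-\delta|$ and $1-w_i$ are all at most $1/10$. For $i\notin I$, the quantity $\sigma_i^2+\beta_i$ is at most $C$ times the $i$th term of (18). For $i\in I$, the same is true of
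$$(a_i-q)^2+(b_i-p)^2+(1-w_i)+\varepsilon_i.$$
For $i\in I$, let $Z_i=X_i-a_i$ on $\{X_i>0\}$ and $Z_i=X_i+b_i$ otherwise. Then
$$EZ_i^2=a_i^2\big(P(X_i>0)-r_i/a_i\big)+b_i^2\big(P(X_i\le0)-r_i/b_i\big)\le H_i^2(1-w_i),$$
and $E|Z_i|^3\le\varepsilon_i+H_iEZ_i^2$. This proves (15). ∎

**Lemma 6.** Let $N\sim\mathrm{Bin}(m,p')$, where $m\to\infty$ and $p'-p=o(m^{-1/2})$. Put $h=(\operatorname{Var}N)^{-1/2}$. If $k$ is an integer and $y=k-mp'$ is bounded, then
$$P(N\le k)-\Phi(hy)-C_E\rho(p')/\sqrt m=c_0h^3Q(y)+o(h^3).\tag{19}$$
Furthermore, as $\ell\to0$ there are binomial systems with $L=\ell$ and $\Delta\ge C_E\ell-c_*\ell^3-o(\ell^3)$.

*Proof.* At a lattice point $x=hy$, Fourier inversion gives equality in (2) if $K$ is replaced by $ve^{iv}/\sin v$ on $(0,T/2)$ and by zero elsewhere. On this interval $|f(t)|\le e^{-2t^2/\pi^2}$, and $f=f^*$ on $[0,t_0]$. The calculation of (17) therefore applies, without the term $T^{-2}/c_0$. Here $\kappa=h(1-2p')$, and (1) gives $\gamma L-3h-\kappa=o(h^3)$. This proves (19).

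Put $m_0=\rho(p)^2/\ell^2$. For bounded $m-m_0$ we have $p_m=p+O(1/m)$ and
$$mp_m=m_0p+(m-m_0)\Big(p+\frac{\rho(p)}{2\rho'(p)}\Big)+O(1/m).$$
The coefficient in parentheses equals $(67-22\sqrt{10})/26$, which is irrational. Hence, for each $\epsilon>0$ and all small $\ell$, there are integers $m,k$ with $|m-m_0|\le C_\epsilon$ and $|k-mp_m-y_*|<\epsilon$. Apply (19) and let $\epsilon\to0$. ∎

## 7. Rigidity

For a system and a threshold $x$, write
$$\mathcal G(X,x)=P(S\le x)-\Phi(x/B)-C_EL.$$

**Proposition 7.** Along a sequence satisfying (14), every sufficiently late system either is binomial or has strictly smaller $\mathcal G$ than some binomial system with the same $L$, at a suitable threshold.

*Proof.* Divide the $X_i$ and $x$ by $h$, so that $X_i=\chi_i-p\mathbf 1_I(i)+Y_i$ and $x\to y_*$. Let $m=|I|$; then $m\to\infty$. Auxiliary letters are defined afresh in this proof.

**Step 1: rounding to the integers.** Let $U_i$ be independent uniform variables on $[0.45,0.55]$, independent of the system. For $|r-1|\le m^{-1/2}$ put
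$$N_i=\lfloor rX_i+p\mathbf 1_I(i)+U_i\rfloor,\quad\mu_i=EN_i,\quad\bar N_i=N_i-\mu_i,\quad\xi_i=rX_i-\bar N_i.$$
With $Y_i^r=Y_i+(r-1)X_i$, we have $|N_i-\chi_i|\le3|Y_i^r|$. Also, $\xi_i$ is the centred version of $Y_i^r-(N_i-\chi_i)$, whose modulus is at most $\min(0.55,4|Y_i^r|)$.

Since $N_i-\chi_i$ is an integer, $\sum E|N_i-\chi_i|\le9\sum E(Y_i^r)^2=O(1)$. Thus, uniformly in $r$,
$$\sum E\xi_iN_i=(r-1)\sum EX_i\chi_i+o(\sqrt m),\qquad\sum EX_i\chi_i\sim mpq.$$
The left side is continuous in $r$. It therefore vanishes at some $r=1+o(m^{-1/2})$. Fix this $r$ and replace $X_i,x$ by $rX_i,rx$. Then, with $\nu_i^2=E\xi_i^2$,
$$X_i=\bar N_i+\xi_i,\quad E\xi_i=0,\quad|\xi_i|\le0.6,\quad\sum E\xi_iN_i=0,\quad\nu^2:=\sum\nu_i^2\to0.\tag{20}$$

Put $N=\sum N_i$, $\xi=\sum\xi_i$, $\bar p=EN/m$ and $h=(\operatorname{Var}N)^{-1/2}\sim(mpq)^{-1/2}$. Let $J_i=N_i\mathbf 1\{N_i\ne1\}$ for $i\in I$, and $J_i=N_i$ otherwise. By (15),
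$$\bar p-p=o(h),\qquad\mathcal E:=\sum E|J_i|^3+\sum_{i\in I}(\mu_i-\bar p)^2\to0.$$
Write $x+EN=k+u$, with $k\in\mathbb Z$ and $|u|\le\frac12$. Then $y=k-EN=x-u$ is bounded. Define
$$\mathcal R=h(\nu^2+u^2)+h^3\mathcal E,\qquad\Xi=\nu\sqrt{\mathcal E}+\sum E|\xi_i|J_i^2.$$
If $\mathcal R=0$, the system is binomial. We have $\Xi\to0$, and
$$h^3\Xi=o(\mathcal R),\qquad h^2\sum E\xi_i^2|J_i|=o(\mathcal R).\tag{21}$$
Indeed, $h^3\nu\sqrt{\mathcal E}\le h\mathcal R$, while
$$|\xi_i|J_i^2\le h^{1/2}|J_i|^3+h^{-1}\xi_i^2,\qquad\xi_i^2|J_i|\le h^{-3/4}\xi_i^2+h^{3/2}|J_i|^3.$$

**Step 2: removing the rounding errors.** For $|t|\le\pi$ let $\varphi_i=Ee^{itN_i}$, $\varphi=\prod\varphi_i$ and $z=e^{it}-1$. Uniformly, $\varphi_i\to q+pe^{it}$ for $i\in I$ and $\varphi_i\to1$ otherwise. So $\operatorname{Re}\varphi_i\ge\delta/2$ eventually.

Each $N_i$ with $i\in I$ has mass at least $1/3$ at both $0$ and $1$. Hence $|\varphi|\le e^{-ct^2/h^2}$. Fourier inversion and the central limit theorem give $P(N=k)\sim c_0h$.

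The function $e_t(j)=e^{itj}-1-jz$ vanishes at $j=0,1$. On the integers it satisfies $|e_t(j)|\le C\min(|tj|,t^2j^2)$. In particular,
$$\varphi_i=1+\mu_iz+Ee_t(J_i).\tag{22}$$
Set
$$g_i=E[\xi_ie^{itN_i}]/\varphi_i,\qquad\tilde g_i=E[\xi_i^2e^{itN_i}]/\varphi_i.$$
Put $d_i=|\mu_i-\bar p|+E|J_i|$ for $i\in I$, and $d_i=(EJ_i^2)^{1/2}$ otherwise. Then $\sum d_i^2=O(\mathcal E)$, and
$$g_i=\frac z{1+\bar pz}E\xi_iN_i+O\big(t^2\nu_id_i+E|\xi_ie_t(J_i)|\big).$$
For $i\in I$ this uses $\varphi_i=1+\bar pz+O(|t|d_i)$. For $i\notin I$ it uses $|E\xi_iN_i|\le\nu_id_i$. The main terms sum to zero by (20), so
$$\Big|\sum g_i\Big|\le C\min(t^2\Xi,|t|\nu).$$
Directly from the definitions,
$$|g_i|\le C|t|\nu_i,\qquad\sum|g_i|\le C|t|\nu/h,\qquad|\tilde g_i|\le C\nu_i^2,$$
$$\tilde g_i=\nu_i^2+O\big(|t|(\nu_i^2+E\xi_i^2|J_i|)\big).$$
Now $E[\xi e^{itN}]=\varphi\sum g_i$ and $E[\xi^2e^{itN}]=\varphi\,[\sum\tilde g_i+(\sum g_i)^2-\sum g_i^2]$. Put $Z=\xi-u$. Fourier inversion and (21) give
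$$E[\xi;N=k]=o(\mathcal R),\qquad E[Z^2;N=k]=c_0h(\nu^2+u^2)+o(\mathcal R).\tag{23}$$

To control large $Z$, let $\Pi=\sum_{i\ne j}\xi_i\xi_j$ and $\Pi'=\sum_{i\ne j}\xi_i^2\xi_j^2$. We claim that
$$Z^4\mathbf 1\{|Z|>0.9\}\le C(\Pi^2+\Pi'+u^2\xi^2).$$
If $|\xi|\le0.8$ and $|Z|>0.9$, then $|u|\ge0.1$ and $|\xi|\ge0.4$, which suffices. If $|\xi|>0.8$, put $\Sigma=\sum\xi_i^2$. Either $\Sigma\le0.8\xi^2$, in which case $\Pi\ge0.2\xi^2$; or $\Sigma>0.8\xi^2$, in which case $\Pi'\ge\Sigma^2-0.36\Sigma\ge\Sigma^2/4$. This proves the claim.

Each $\xi_i$ occurs with degree at most two in each monomial on the right. Fourier inversion and the bounds on $\sum|g_i|$ and $\sum|\tilde g_i|$ therefore give
$$\sup_jE[Z^4;\ |Z|>0.9,\ N=j]\le Ch\nu^2(\nu^2+u^2)=o(\mathcal R).\tag{24}$$

Let $\lambda=h\phi(hy)/P(N=k)$, so that $\lambda\to1$. Once $|\lambda-1|\le0.02$, we have pointwise
$$\mathbf 1\{N+Z\le k\}-\mathbf 1\{N\le k\}\le-\Big(\lambda Z+\frac{Z^2}{10}\Big)\mathbf 1\{N=k\}+\frac{CZ^4\mathbf 1\{|Z|>0.9\}}{(1+|N-k|)^4}.$$
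Indeed, for $|Z|\le0.9$ the left side is $-\mathbf 1\{N=k,Z>0\}$. In general it is positive only if $0<N-k\le|Z|$. Taking expectations and using (23) and (24),
$$P(S\le x)-P(N\le k)\le h\phi(hy)u-\tfrac{c_0}{10}h(\nu^2+u^2)+o(\mathcal R).$$
By (20), $B^2=h^{-2}+\nu^2$. Hence
$$\Phi(x/B)=\Phi(hy)+h\phi(hy)u+O\big(h^3(\nu^2+u^2)\big).$$

It remains to compare the Lyapunov ratios. For suitable constants $c_i$,
$$\bar N_i|\bar N_i|=c_i+\big(\bar p^2+(1-\bar p)^2\big)N_i+O(d_i+J_i^2).$$
Expand $|\bar N_i+\xi_i|^3$ to first order in $\xi_i$ and use (20). The result is
$$L(X)-L(\bar N)=O\big(h^3(\Xi+\nu^2)\big)=o(\mathcal R).\tag{25}$$
Altogether,
$$\mathcal G(X,x)\le\mathcal G(\bar N,y)-\tfrac{c_0}{10}h(\nu^2+u^2)+o(\mathcal R).\tag{26}$$

**Step 3: comparison with a binomial law.** Let $\mathcal B(p')$ be the value of $\mathcal G$ for the centred $\mathrm{Bin}(m,p')$ system at threshold $k-mp'$. Let $N^0\sim\mathrm{Bin}(m,\bar p)$, which has the same mean as $N$.

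Write $\dot V,\dot\kappa,\dot\beta$ for the differences between the systems of $N$ and $N^0$ in their summed second, third, and absolute third central moments. Note that
$$\sum_{i\in I}(\mu_i-\bar p)=-\sum_{i\notin I}\mu_i=O(\mathcal E).\tag{27}$$
Taylor expansion in the $\mu_i$ shows that $\dot V,\dot\kappa,\dot\beta=O(\mathcal E)$. It also shows that
$$\sum\log(1+\mu_iz)-m\log(1+\bar pz)$$
and its first four $t$-derivatives are $O(\mathcal E)$ on $[-\pi,\pi]$. By (22),
$$\log\varphi_i=\log(1+\mu_iz)+\frac{Ee_t(J_i)}{1+\mu_iz}+O(t^4E|J_i|^3).$$
Let $r_4(v)=e^{iv}-\sum_{j=0}^3(iv)^j/j!$, so that $|r_4(v)|\le\min(v^4/24,|v|^3/3)$. Expanding $e_t$, we obtain
$$\Lambda:=\sum\log\varphi_i-m\log(1+\bar pz)=-\frac{\dot Vt^2}2-\frac{i\dot\kappa t^3}6+\sum Er_4(tJ_i)+O(\mathcal Et^4).$$
The polynomial part is identified by the first three cumulants. Since $\Lambda=O(\mathcal Et^2)$, the same expansion holds for $e^\Lambda-1$.

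Fourier inversion gives
$$P(N\le k)-P(N^0\le k)=\frac1{2\pi}\int_{-\pi}^\pi\frac{(1+\bar pz)^me^{-itk}}{1-e^{it}}\,(e^\Lambda-1)\,dt.$$
The fraction inside the integral equals
$$\frac it\Big[e^{-t^2/(2h^2)}\Big(1-it(y+\tfrac12)-\frac{i\delta t^3}{6h^2}\Big)+o(h)e^{-ct^2/h^2}\Big].$$
Use the quartic bound on $r_4$ when $|J_i|\le h^{-1/2}$, and the cubic bound otherwise. With $\mathcal E_\infty=\sum E[|J_i|^3;|J_i|>h^{-1/2}]$, this gives
$$P(N\le k)-P(N^0\le k)\le c_0h^3\Big[\frac{\dot\kappa}6-\dot V\Big(\frac y2+\frac{1+\delta}4\Big)+\frac{\mathcal E_\infty}3+o(\mathcal E)\Big].$$
Up to $o(h^3\mathcal E)$, the corresponding differences of the terms $-\Phi$ and $-C_EL$ are
$$\tfrac12c_0h^3y\dot V\qquad\text{and}\qquad-\tfrac16c_0h^3\big(\gamma\dot\beta-\tfrac32(3+\delta)\dot V\big).$$
Adding the three contributions,
$$\mathcal G(\bar N,y)-\mathcal B(\bar p)\le-\tfrac16c_0h^3\big[\gamma\dot\beta-\dot\kappa-3\dot V-2\mathcal E_\infty+o(\mathcal E)\big].\tag{28}$$

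To bound the bracket, put $\Psi(v)=\gamma|v|^3-v^3-3v^2$. This function vanishes at $-p$ and at $q$. By (1), for $0\le\mu\le1$,
$$d(\mu):=(1-\mu)\Psi(-\mu)+\mu\Psi(1-\mu)=2\gamma\mu(1-\mu)(\mu-p)^2.$$
Also
$$\gamma\dot\beta-\dot\kappa-3\dot V=\sum E\Psi(\bar N_i)-m\,d(\bar p).$$
For $i\in I$, subtract from $j\mapsto\Psi(j-\mu_i)$ its affine interpolant at $0$ and $1$. The coefficients of this interpolant tend to zero uniformly in $i$, so
$$E\Psi(\bar N_i)=d(\mu_i)+E[\Psi(J_i-p);J_i\ne0]+o(E|J_i|^3).$$
For $i\notin I$, we have $E\Psi(\bar N_i)=E\Psi(J_i)+o(E|J_i|^3)$, again uniformly.

For integers $j$, we have $\Psi(j-p)\ge|j|^3$ when $j\ne0,1$, and always $\Psi(j)\ge|j|^3$. Both are at least $4|j|^3$ for large $|j|$. Finally, $d'(p)=0$ and $d''(p)=6$, so (27) gives
$$\sum_{i\in I}d(\mu_i)-m\,d(\bar p)=3\sum_{i\in I}(\mu_i-\bar p)^2+o(\mathcal E).$$
The bracket in (28) is therefore at least $(1-o(1))\mathcal E$. Combining this with (26), we have eventually
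$$\mathcal G(X,x)\le\mathcal B(\bar p)-c\mathcal R.\tag{29}$$

**Step 4: restoring the Lyapunov ratio.** By (14), (19) and (29), $\mathcal R=O(h^3)$. Hence $u\to0$ and $y\to y_*$. By (25) and Step 3,
$$L(X)-\rho(\bar p)/\sqrt m=O\big(h^3(\mathcal E+\Xi+\nu^2)\big),$$
which is both $O(\mathcal R)$ and $o(h^3)$. Since $\rho'(p)\ne0$, there is $p'=\bar p+\tau/m$ such that
$$\rho(p')/\sqrt m=L(X),\qquad\tau=O(\mathcal R/h^3),\qquad\tau\to0.$$

By (19), the functions $v\mapsto h^{-3}\mathcal B(\bar p+v/m)$ converge uniformly on $[-1,1]$ to $c_0Q(y_*-v)$. Their second derivatives are bounded. Indeed, the second $v$-derivative of the binomial distribution function is $(1-1/m)(\pi_k-\pi_{k-1})$, where $\pi_j$ are the $\mathrm{Bin}(m-2,\bar p+v/m)$ probabilities. This is $O(h^3)$, because $\pi_k=O(h)$ and $\pi_k/\pi_{k-1}=1+O(h^2)$. The other two terms of $\mathcal B$ have second derivatives $O(h^3)$ by direct differentiation.

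Consequently the first derivatives also converge uniformly. Since $Q'(y_*)=0$,
$$\mathcal B(p')-\mathcal B(\bar p)=o(h^3|\tau|)=o(\mathcal R).$$
By (29), eventually $\mathcal G(X,x)\le\mathcal B(p')-c\mathcal R/2$. The binomial system with parameter $p'$ has the same Lyapunov ratio as $X$. As $\mathcal R>0$ for a nonbinomial system, the proposition follows. ∎

## 8. Proof of Theorem 2

Let $\Delta_b(\ell)$ be the supremum of $\Delta$ over binomial systems with $L=\ell$. By Lemma 6, every sequence of systems with $L\to0$ and $\Delta\ge\Delta_b(L)-L^4$ satisfies (14), after normalisation and possibly reflection. Proposition 5 then gives the asymptotic formula for $\Delta^*$.

Suppose that nonbinomial systems with $\Delta\ge\Delta_b(L)$ existed for arbitrarily small $L$. Proposition 7 would produce a binomial system with the same $L$ and with $\Delta>\Delta_b(L)$, which is impossible. Thus, for all small $\ell$, every nonbinomial system with $L=\ell$ has $\Delta<\Delta_b(\ell)=\Delta^*(\ell)$.

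Finally, apply (15) to binomial systems with $L=\ell$ and $\Delta\ge\Delta_b(\ell)-\ell^4$. It forces $p_m\to p$ as $\ell\to0$. For small $\ell$, all such systems therefore have $p_m\ge1/4$, and so $m\le\rho(1/4)^2/\ell^2$. There are only finitely many such $m$, so the supremum is attained. ∎
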